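\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\bs}{\mathsf{b}}
\newcommand{\As}{\mathsf{A}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\Is}{\mathsf{I}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\nab}{\nabla}
\newcommand{\vep}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
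\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dive}{div}

\title[The Euler limit of the Coulomb gas]{The incompressible Euler equation as the hydrodynamic limit of the Coulomb gas at any temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the incompressible Euler equation from the Newtonian dynamics of the one-component plasma, with the exact Coulomb interaction, in any dimension $d\ge3$ and at any fixed positive temperature. As in the theorem of Olla, Varadhan and Yau for short-range forces, the particles also undergo rare random collisions which conserve momentum and energy. Their rate vanishes on the microscopic time scale and may diverge arbitrarily slowly on the macroscopic one. No assumption is made on the absence of phase transitions.

The scaling is the threshold of the supercritical mean-field limit, at which the additive error in the sharp commutator estimate is as large as the kinetic energy of the fluid. We show that this error disappears along the dynamics once the modulated energy is replaced by the relative entropy. The proof rests on two facts about infinite Coulomb systems: energy lost in a local limit must be paid for in entropy, and no stationary Gibbs state of finite energy carries a shear stress.
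\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Motivation}
Let $d\ge3$, and let $\g_1$ be the mean-zero solution of $-\Delta\g_1=\delta_0-1$ on the unit torus $\T^d$. Consider $N$ equal charges moving in a neutralizing background,
\begin{equation}\label{eq:newton}
\dot y_i=v_i,\qquad \dot v_i=-\frac1{\vep^2N}\sum_{j\ne i}\nab\g_1(y_i-y_j),\qquad 1\le i\le N.
\end{equation}
The potential energy is $H=\frac1{\vep^2N}\sum_{i<j}\g_1(y_i-y_j)$, which is $N\vep^{-2}$ times the \emph{modulated energy} of the configuration relative to the uniform density. As $\vep\to0$, the charge is forced to remain uniform, and one expects the plasma to follow the incompressible Euler equation
\begin{equation}\label{eq:euler}
\partial_tu+u\cdot\nab u=-\nab p,\qquad \dive u=0.
\end{equation}

For cold solutions of the Vlasov--Poisson equation, this was proved by Brenier \cite{Br}. For the particle system, the joint limit $\vep\to0$, $N\to\infty$ is called a \emph{supercritical mean-field limit}. It was first carried out by Han-Kwan and Iacobelli \cite{HkI}, using the method of \cite{Se}. One differentiates $H+\frac12\sum_i|v_i-u(y_i)|^2$ in time, and the difficult term is the \emph{commutator}
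\begin{equation}\label{eq:defA}
\As[\xi]:=\frac1{\vep^2N}\sum_{i<j}\big(\xi(y_i)-\xi(y_j)\big)\cdot\nab\g_1(y_i-y_j),
\end{equation}
evaluated at $\xi=u$. The sharp commutator estimate, due to \cite{Se23,Ro} in the Coulomb case and extended to Riesz interactions and to all orders by Rosenzweig and Serfaty \cite{RS}, reads here
\begin{equation}\label{eq:sharp}
|\As[\xi]|\le C\|\nab\xi\|_{L^\infty}\big(H+C\vep^{-2}N^{1-\frac2d}\big).
\end{equation}
It yields \eqref{eq:euler}, and in confined geometries the Lake equation, provided that the data are monokinetic and $\vep\gg N^{-1/d}$ \cite{Ro,RSlake}. See \cite{Ro26} for a survey. The additive error in \eqref{eq:sharp} cannot be improved, and convergence in modulated energy may fail without the restriction on $\vep$.

The question we address is what happens at the threshold
\begin{equation}\label{eq:threshold}
\vep=N^{-1/d}.
\end{equation}
This is the hydrodynamic regime of a plasma at fixed coupling. In units of the interparticle distance, \eqref{eq:newton} describes unit charges at unit density, observed over distances and times of order $L=N^{1/d}$. At positive temperature, the energy of the microscopic arrangement, the thermal energy and the kinetic energy of the flow are then all of order $N$. The additive error in \eqref{eq:sharp} is the size of the microscopic stress. To obtain \eqref{eq:euler}, one has to show that this stress is isotropic.

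For short-range forces, the reference result in such a regime is the derivation of the compressible Euler equations by Olla, Varadhan and Yau \cite{OVY}. They add a weak conservative noise to the velocities, as a substitute for ergodic properties which remain unproved; see also \cite{FFL,LO}. Their theorem requires a kinetic energy with bounded gradient and a solution which avoids phase transitions. Incompressible equations have been derived from stochastic lattice gases \cite{EMY,QY}, and from hard spheres in the dilute limit, by way of the Boltzmann equation \cite{DHM}. To our knowledge, no fluid equation has been derived for Coulomb particles at fixed coupling.

Two obstacles are specific to that setting. The interaction is singular and not integrable at infinity, so that the thermodynamic formalism used in \cite{OVY} is unavailable. Moreover, little is known about the phases of the Coulomb gas, which is expected to crystallize in dimension three. Even at equilibrium, the finest results on the commutator in dimension $d\ge3$ assume the absence of phase transitions \cite{Se23}.

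\subsection{Main results}
We assume \eqref{eq:threshold} from now on. Fix a continuous function $a$ on $[0,\infty)^2$ with
\begin{equation}\label{eq:rate}
0<a(r,w)\le \frac{Ce^{-r}}{1+w}.
\end{equation}
In addition to following \eqref{eq:newton}, each pair $i<j$ undergoes elastic collisions at rate $\gamma_Na_{ij}$, where $a_{ij}:=a(L|y_i-y_j|,|v_i-v_j|)$. At a collision, the two velocities are replaced by
\[
\frac{v_i+v_j}2\pm\frac{|v_i-v_j|}2\,\sigma,
\]
with $\sigma$ uniform on the unit sphere. We suppose that
\begin{equation}\label{eq:gamma}
\gamma_N\to\infty,\qquad \gamma_N/L\to0.
\end{equation}
Thus a typical particle has $O(\gamma_N)$ collisions per unit time, during which of order $L$ plasma periods elapse. Momentum and energy are conserved. Since the interaction is repulsive and the jump rates are bounded for fixed $N$, the process is defined for all times. We denote its law by $f_t$.

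For $\beta>0$ and a vector field $u$, the local Gibbs measure is the probability measure
\[
Q_u\propto\exp\Big(-\beta H-\frac\beta2\sum_{i=1}^N|v_i-u(y_i)|^2\Big)\,dy\,dv .
\]
We write $Q$ for $Q_0$. The law $\mathbb Q$ of the positions under $Q_u$ is the Coulomb gas at inverse temperature $\beta$, and it does not depend on $u$. Relative entropy is denoted by $\Ent(\cdot|\cdot)$.

\begin{thm}[Euler limit]\label{thm:main}
Let $d\ge3$ and $\beta>0$, and let $(u,p)$ be a smooth solution of \eqref{eq:euler} on $[0,T]\times\T^d$. Set $\Hc(t):=\Ent(f_t|Q_{u(t)})$, and assume that $\Hc(0)=O(N)$. There is $C>0$, depending only on $d$, such that for every $t\in[0,T]$,
\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\frac{\Hc(t)}N\le e^{Ct\|\nab u\|_{L^\infty}}\limsup_{N\to\infty}\frac{\Hc(0)}N.
\end{equation}
If $\Hc(0)=o(N)$, then $\sup_{t\le T}\Hc(t)=o(N)$. In that case, for every $t\le T$ and every continuous $\varphi$ with $|\varphi(y,v)|\le C(1+|v|^2)$,
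\begin{equation}\label{eq:emp}
\frac1N\sum_{i=1}^N\varphi(y_i(t),v_i(t))\longrightarrow\Big(\frac\beta{2\pi}\Big)^{d/2}\int_{\T^d\times\R^d}\varphi(y,v)\,e^{-\frac\beta2|v-u(t,y)|^2}dy\,dv
\end{equation}
in $L^1$ of the probability space.
\end{thm}

Rescaling time and velocities, one obtains the same statement for $\vep=\lambda N^{-1/d}$ with any fixed $\lambda>0$, however small.

The main step is a commutator estimate, averaged along the dynamics, which has no additive error of order $N$. Let $f_t^X$ denote the law of the positions.

\begin{thm}[Commutator estimate along the flow]\label{thm:comm}
Assume that $\Ent(f_0|Q)=O(N)$. There is $C>0$, depending only on $d$, such that for every $t>0$ and every smooth divergence-free vector field $\xi$ on $[0,t]\times\T^d$,
\[
\beta\,\Big|\int_0^t\E\,\As[\xi(s)]\,ds\Big|\le C\|\nab\xi\|_{L^\infty}\int_0^t\Ent(f_s^X|\mathbb Q)\,ds+o(N).
\]
\end{thm}

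This rests in turn on a form of Pascal's law for infinite Coulomb systems. In the next statement, $G^r$ is the Coulomb kernel truncated at distances of order $r$. Finite energy and Gibbsianity are defined in Sections \ref{ssec:stat} and \ref{sec:shear}.

\begin{thm}[Isotropy of the stress]\label{thm:pascal}
Let $P$ be a stationary Gibbsian point process of finite energy in $\R^d$, with pair correlation measure $\Cs$. For every traceless matrix $M$,
\[
\lim_{r\to\infty}\int_{\R^d}(Mx)\cdot\nab G^r(x)\,\Cs(dx)=0.
\]
\end{thm}

\begin{remark}
We do not treat the deterministic dynamics $\gamma_N=0$. Nor do we address the derivation of the Vlasov--Poisson equation from \eqref{eq:newton} with $\vep=1$, for which we refer to \cite{DJ,NN}. The proof gives no rate of convergence, it uses $d\ge3$, and the reference temperature is constant in space.
\end{remark}

\subsection{Proof method: energy defects and slip}
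We use Yau's relative entropy method \cite{Yau}. The quantity $\Hc$ is a modulated free energy in the sense of \cite{BJW}, measured from its minimum. Because the limit is incompressible and isothermal, its evolution involves neither the thermodynamic pressure nor the energy current. This is why we need no equation of state and can keep the Newtonian kinetic energy. What remains is the traceless part of the stress.

To study it, we look at the configuration from a random point of space-time and let $N\to\infty$. This produces a stationary point process $P$. Part of the energy may be lost in the limit, in close pairs, in rare dense clusters or in long waves. We call the loss $\Ds$. The stress lost in the limit is at most $C\Ds$, by the stress-tensor identity behind \eqref{eq:sharp}. We prove that $\beta\Ds$ is at most the relative entropy per particle. To do so, we cut the configuration into large cells and permute them at random, which removes the defect at negligible cost in entropy. Averaging over localizations goes back to work on the thermodynamic limit of Coulomb matter, such as \cite{GS}. Here, cells with soft edges take the place of the screening constructions of \cite{LS17,AS}.

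The collisions make the limiting velocities exchangeable and isotropic. As in \cite{OVY,FFL,LO}, invariance under the Hamiltonian flow then forces $P$ to be Gibbsian. In our setting, the temperature is unknown and the Gibbs property holds only up to a uniform electric field. Theorem \ref{thm:pascal} is insensitive to both.

To prove it, we shear the particles of a large box and let them slip along its sides. The energy changes by the shear stress times the volume, up to a smaller term, and the entropy is essentially unchanged. In a Gibbs state, the energy cannot decrease in this way. The same balance of volume against surface is the physicists' reason why a solid at positive temperature eventually flows \cite{SBK}. The vanishing of the anisotropy for the equilibrium measure of the two-dimensional gas was obtained in \cite{LS18} from expansions of the partition function. Our argument uses no such expansion and applies to every phase.

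\subsection{Organization of article}
Section \ref{sec:ME} introduces local limits and the energy defect, and Section \ref{sec:defect} bounds the defect by the entropy. Theorem \ref{thm:pascal} is proved in Section \ref{sec:shear}. Section \ref{sec:dyn} shows that local limits of the dynamics are Gibbsian. Theorems \ref{thm:comm} and \ref{thm:main} are proved in Section \ref{sec:euler}.

\subsection{Notation}
We use the microscopic positions $x_i=Ly_i$ on $\T_L:=\R^d/L\Z^d$, and we write $x_{ij}=x_i-x_j$. With $\g_L(x):=L^{2-d}\g_1(x/L)$, we have $H=\sum_{i<j}\g_L(x_{ij})$. The Coulomb kernel $\g=c_d|x|^{2-d}$ solves $-\Delta\g=\delta_0$, and $\g_L-\g\to0$ locally uniformly. A configuration $X$ is identified with its counting measure, and $\nu:=X-dx$ is its charge.

We set $e_k(x)=e^{ik\cdot x}$, $\hat\varphi(k)=\int\varphi e_{-k}$ and $\jp k=(1+|k|^2)^{1/2}$, and we use the weight
\[
\m(k):=|k|^{-2}\jp k^{-d},\qquad \m(0):=+\infty.
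\]
The function $\zeta:[0,\infty)\to[0,1]$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

For small $\eta>0$, let $\chi_1:\R\to[0,1]$ be smooth, equal to $1$ for $|t|\le\frac12-\eta$ and to $0$ for $|t|\ge\frac12+\eta$, with $\sum_{n\in\Z}\chi_1(\cdot+n)=1$. We set $\chi(x)=\prod_{a=1}^d\chi_1(x^a)$ and $\chi_R=\chi(\cdot/R)$.

The \emph{entropy inequality} is $\E_f\Psi\le\Ent(f|f')+\log\E_{f'}e^{\Psi}$.

\section{The modulated energy}\label{sec:ME}

\subsection{Splitting of scales}
Fix a smooth radial probability density $\rho$ supported in $B_1$, and let $\rho_r=r^{-d}\rho(\cdot/r)$. Set
\[
\g^r:=\g*\rho_r*\rho_r,\qquad G^r:=\g-\g^r,\qquad \hat\g^r(k)=|k|^{-2}\hat\rho(rk)^2,
\]
and $\g_L^r:=\g_L*\rho_r*\rho_r$. By Newton's theorem, $G^r$ vanishes outside $B_{2r}$ and
\begin{equation}\label{eq:G}
0\le G^r\le\g,\qquad|\nab G^r|\le|\nab\g|,\qquad G^{C_0r}\ge\tfrac12\g\ \text{ on }B_{2r},
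\end{equation}
for a constant $C_0$ depending only on $d$ and $\rho$. For $L>4r$, we have $\g_L=G^r-L^{-d}\int G^r+\g_L^r$. Hence
\begin{equation}\label{eq:split}
H=\sum_{i<j}G^r(x_{ij})+V_r-N\big(c_r+o(1)\big),\qquad V_r:=\frac12\int_{\T_L}|\nab\g_L*\rho_r*\nu|^2,
\end{equation}
where $c_r:=\frac12\int G^r+\frac12\g^r(0)$ and the $o(1)$ is deterministic. In particular, $H\ge-CN$.

Given a law on configurations, define its spectral measure by
\[
S_N:=N^{-2}\sum_{k\in\frac{2\pi}L\Z^d\setminus\{0\}}\E|\hat\nu(k)|^2\,\delta_k.
\]
Then $\frac1N\E\|\varphi*\nu\|_{L^2(\T_L)}^2=\int|\hat\varphi|^2dS_N$ and $\frac1N\E V_r=\frac12\int\hat\g^r\,dS_N$.

\begin{lemma}\label{lem:apriori}
Suppose that $\E H\le CN$. Then, for every fixed $r>0$,
\begin{equation}\label{eq:apriori}
\E\sum_{i<j}G^r(x_{ij})+\E V_r+\E\sum_{i,j}e^{-|x_{ij}|/2}\le C_rN,\qquad\int\m\,dS_N\le C.
\end{equation}
For $\varphi\in C^1(\T^d)$ of mean zero, $\E|\sum_i\varphi(y_i)|\le C\|\nab\varphi\|_{L^\infty}N/L$.
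\end{lemma}

\begin{proof}
The first two terms are bounded by \eqref{eq:split}. By \eqref{eq:G}, the numbers $n_c$ of points in the cubes of a grid of mesh about one then satisfy $\E\sum_cn_c^2\le CN$. This bounds the third term by Cauchy--Schwarz.

Fix $r_0$ such that $\hat\rho(r_0k)\ge\frac12$ for $|k|\le1$. Taking $\varphi=\rho_{r_0}e_k$ gives $S_N(B(k,1))\le C$ for all $k$, and the bound on $V_{r_0}$ gives $\int_{B_1}|k|^{-2}dS_N\le C$. These two bounds imply the one on $\int\m\,dS_N$.

For the last claim, replace $\nu$ by $\rho_1*\nu=-\Delta(\g_L*\rho_1*\nu)$, at a cost $O(N/L)$, and integrate by parts.
\end{proof}

\subsection{Stationary processes}\label{ssec:stat}
Let $P$ be a translation-invariant point process in $\R^d$ with locally finite second moments. Its pair correlation measure $\Cs$ and its spectral measure $S$ are defined by
\[
\int\kappa\,d\Cs=\E\sum_{x\in X\cap[0,1]^d}\ \sum_{x'\in X\setminus\{x\}}\kappa(x-x'),\qquad\E|\nu(\varphi)|^2=\int|\hat\varphi|^2\,dS .
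\]
We say that $P$ has \emph{finite energy} if $\int G^1d\Cs+\int\m\,dS<\infty$. In that case $X$ is simple, and $S(\{0\})=0$. By the mean ergodic theorem, the intensity of $X$ conditionally on the invariant $\sigma$-algebra is one. Finite energy passes to any stationary law bounded by a multiple of $P$. For $K\in C_c^\infty(\R^{2d})$, we have
\begin{equation}\label{eq:bilinear}
\E\iint K\,d\nu\,d\nu=\int\Big(\iint K(x,x')e^{ik\cdot(x-x')}dx\,dx'\Big)dS(k).
\end{equation}
The energy per volume is
\begin{equation}\label{eq:defe}
e(P):=\frac12\int G^r\,d\Cs+v_r(P)-c_r,\qquad v_r(P):=\frac12\int\hat\g^r\,dS.
\end{equation}
It does not depend on $r$, because $\int\kappa\,d(\Cs+\delta_0-dx)=\int\hat\kappa\,dS$ for $\kappa=G^{r'}-G^r$. By dominated convergence,
\begin{equation}\label{eq:limits}
\lim_{r\to0}\big(v_r(P)-\tfrac12\g^r(0)\big)=e(P),\qquad\lim_{r\to\infty}v_r(P)=0 .
\end{equation}

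We next define the force. As $r'\to\infty$, the field $\nab(G^{r'}-G^r)*\nu$ converges in $L^2(P)$, locally uniformly with all its derivatives. This follows from the spectral representation and Sobolev embedding. The limit is the gradient of a smooth function $h^r$ satisfying $-\Delta h^r=\rho_r*\rho_r*\nu$. For $x\in X$, set
\begin{equation}\label{eq:force}
F^r(x):=-\sum_{x'\in X\setminus\{x\}}\nab G^r(x-x'),\qquad F(x):=\lim_{r'\to\infty}F^{r'}(x)=F^r(x)-\nab h^r(x).
\end{equation}

Every invariant random variable has a version which is unchanged when finitely many points are added or removed. Indeed, it suffices to treat bounded variables. Such a variable is an almost sure limit of ergodic averages of bounded local functions, and these averages have the stated property. We always use such versions.

For a compactly supported measure $\mu$, let $\|\mu\|_r^2:=\iint\g^r(x-x')\,d\mu(x)\,d\bar\mu(x')$.

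\begin{lemma}\label{lem:packet}
Let $(\phi_R)_{R\ge1}$ be bounded in $C_c^\infty(\R^d)$, let $k\ne0$, and set $\mu_R=\phi_R(\cdot/R)e_k$. Then $R^{-d}\|\mu_R\|_r^2\le C_r\m(k)$, and
\[
R^{-d}\|\mu_R\|_r^2-\hat\g^r(k)\|\phi_R\|_{L^2}^2\to0\qquad\text{as }R\to\infty.
\]
The scalar product of two such families with distinct nonzero frequencies is $o(R^d)$.
\end{lemma}

\begin{proof}
We have $R^{-d}\|\mu_R\|_r^2=(2\pi)^{-d}\int\hat\g^r(k+q/R)|\hat\phi_R(q)|^2dq$. For $|q|\le R|k|/2$, the first factor is at most $C_r\m(k)$, and it tends to $\hat\g^r(k)$. For the other $q$, it is at most $R^2|q+Rk|^{-2}$, which is locally integrable since $d\ge3$. By the rapid decay of $\hat\phi_R$, these $q$ contribute at most $CR^2\jp{Rk}^{-d-2}$. This is bounded by $C\m(k)$ and tends to zero. The same argument shows that the frequencies outside any fixed neighborhood of $k$ contribute $o(R^d)$ to $\|\mu_R\|_r^2$, which gives the last assertion.
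\end{proof}

\subsection{Local limits and the energy defect}\label{ssec:local}
Fix $t>0$. For each $N$, let $(f_s^X)_{0\le s\le t}$ be laws on $\T_L^N$ under which $\E H\le CN$. Choose $(s,y)$ uniformly in $[0,t]\times\T^d$, sample a configuration from $f^X_s$, extend it periodically, and translate it by $-Ly$. We write $\bar\E$ for the expectation including the average over $(s,y)$.

Along a subsequence, the joint law of $(s,y)$ and the translated configuration converges, for the vague topology on configurations, and $\frac1N\bar\E H$ converges to some $\bar e$. Let $P$ be the limiting law of the configuration.

For a smooth function $\omega(s,y)$, define $\Cs^\omega$ like $\Cs$, with the factor $\omega(s,y)$ inserted in the expectation. If $\omega$ is positive with mean one, then $\Cs^\omega$ is the pair correlation measure of the law $P^\omega$ obtained by weighting with $\omega$. The laws $P$ and $P^\omega$ are stationary, since a fixed translation changes $y$ by $O(1/L)$.

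\begin{lemma}\label{lem:defect}
The process $P$ has finite energy, and $\Ds:=\bar e-e(P)$ is nonnegative. For every $r>0$,
\begin{equation}\label{eq:defV}
\limsup_{N\to\infty}\frac1N\bar\E V_r\le v_r(P)+\Ds .
\end{equation}
If $\kappa$ has bounded support, is continuous away from the origin and satisfies $|\kappa|\le\g$, then
\begin{equation}\label{eq:defK}
\limsup_{N\to\infty}\Big|\frac1N\bar\E\sum_{i\ne j}\omega(s,y_i)\kappa(x_{ij})-\int\kappa\,d\Cs^\omega\Big|\le4\|\omega\|_{L^\infty}\Ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $S_N$ be the spectral measure of the time-averaged law. By Fatou's lemma, $\int|\hat\varphi|^2dS\le\liminf\int|\hat\varphi|^2dS_N$ for all $\varphi\in C_c^\infty$. The $S_N$ are uniformly tempered, so $S$ is dominated by each of their vague limit points. Hence $\int\m\,dS<\infty$ and $v_r(P)\le\liminf\frac1N\bar\E V_r$. Fatou's lemma also gives $\frac12\int G^rd\Cs\le\liminf\frac1N\bar\E\sum_{i<j}G^r(x_{ij})$.

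By \eqref{eq:split} and \eqref{eq:defe},
\[
\Ds=\lim_{N\to\infty}\Big[\Big(\frac1N\bar\E\sum_{i<j}G^r(x_{ij})-\frac12\int G^rd\Cs\Big)+\Big(\frac1N\bar\E V_r-v_r(P)\Big)\Big].
\]
Both terms in parentheses have a nonnegative lower limit. So $\Ds\ge0$, and each has upper limit at most $\Ds$. This proves \eqref{eq:defV}.

For \eqref{eq:defK}, choose $r$ with $G^r\ge\g/2$ on the support of $\kappa$. Then apply Fatou's lemma to the two nonnegative kernels $2\|\omega\|_{L^\infty}G^r\pm\omega\kappa$.
\end{proof}

\section{The defect is controlled by the entropy}\label{sec:defect}

\begin{prop}\label{prop:defect}
In the setting of Section \ref{ssec:local},
\[
\beta\Ds\le\liminf_{N\to\infty}\frac1{Nt}\int_0^t\Ent(f_s^X|\mathbb Q)\,ds .
\]
\end{prop}

\begin{proof}
By convexity, it suffices to bound $\Ent(f|\mathbb Q)$ from below, where $f$ is the time average of $f_s^X$. We may assume that it is finite. Let $X$ have law $f$, and let $\Ss$ denote differential entropy, or Shannon entropy for discrete variables. For any other random configuration $X'$, the nonnegativity of its relative entropy with respect to $\mathbb Q$ gives
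\begin{equation}\label{eq:compare}
\Ent(f|\mathbb Q)\ge\beta\big(\E H(X)-\E H(X')\big)+\Ss(X')-\Ss(X).
\end{equation}
We construct $X'$ in terms of parameters $K,R_0,\eta,r$. After $N\to\infty$, we let $K\to\infty$, $R_0\to\infty$, $\eta\to0$ and $r\to0$, in this order.

\smallskip
\noindent\textbf{Step 1: the competitor.}
Let $\ell\in[L/R_0,L/R_0+\sqrt L]$ be an integer, to be chosen below. Set $R=L/\ell$, so that $R\to R_0$. Let $\Lambda\subset\T_L$ be a uniformly random translate of the grid of mesh $R$. It has $J=\ell^d$ points. Let $\pi$ be a uniformly random permutation of $\Lambda$. With $\chi^a:=\chi_R(\cdot-a)$, define the Markov kernel
\[
\mathsf T\delta_x:=\sum_{a\in\Lambda}\chi^a(x)\,\delta_{x+\pi(a)-a}.
\]
It preserves Lebesgue measure, because $\sum_a\chi^{\pi(a)}=1$.

Let $n_i:=\sum_j\zeta(|x_{ij}|)$ and $\zeta_i:=\zeta(n_i/K)$. Independently for each $i$, we \emph{keep} the point $x_i$ with probability $\zeta_i$, and we then sample $x_i'$ from $\rho_r*\mathsf T\delta_{x_i}$. Otherwise, we sample $x_i'$ uniformly in $\T_L$. By \eqref{eq:apriori}, the expected number of indices with $\zeta_i<1$ is at most $CN/K$.

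Let $I$ be the set of kept indices. Given $(\Lambda,\pi,I)$, the passage from $X$ to $X'$ is a Markov kernel preserving Lebesgue measure, so it does not decrease entropy. Therefore
\begin{equation}\label{eq:entloss}
\Ss(X')\ge\Ss(X'|\Lambda,\pi,I)\ge\Ss(X|I)\ge\Ss(X)-\Ss(I)\ge\Ss(X)-CN\frac{\log K}K .
\end{equation}

\smallskip
\noindent\textbf{Step 2: its energy.}
Write $\|\mu\|^2:=\iint\g_L^r\,d\mu\,d\mu$ and $\nu^K:=\sum_i\zeta_i\delta_{x_i}-dx$. The kernel $\g_L$ has mean zero, and the $x_i'$ are conditionally independent. Hence
\begin{equation}\label{eq:Hprime}
2\,\E[H(X')\,|\,X,\Lambda,\pi]=\|\mathsf T\nu^K\|^2-\sum_i\zeta_i^2\|\mathsf T\delta_{x_i}\|^2 .
\end{equation}
A term of the last sum equals $\g_L^r(0)$ when $\zeta_i=1$ and $\max_a\chi^a(x_i)=1$. So the sum has expectation at least $N\g_L^r(0)(1-C\eta-C/K)$.

The Fourier transform of $\mathsf T\nu^K$ is $\sum_ae^{-ik\cdot(\pi(a)-a)}\widehat{\chi^a\nu^K}(k)$. For $k\in\frac{2\pi}R\Z^d$, it equals $\hat\nu^K(k)$. For the other $k\in\frac{2\pi}L\Z^d$ and $a\ne b$, the average of $e^{-ik\cdot(\pi(a)-\pi(b))}$ over $\pi$ is $-1/(J-1)$. Since $\sum_{a\ne b}z_a\bar z_b\ge-\sum_a|z_a|^2$ for complex numbers $z_a$, we obtain
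\[
\E_\pi\|\mathsf T\nu^K\|^2\le\frac J{J-1}\sum_{a\in\Lambda}\|\chi^a\nu^K\|^2+\mathsf B_\ell,\qquad\mathsf B_\ell:=L^{-d}\sum_{k\in\frac{2\pi\ell}L\Z^d\setminus\{0\}}\hat\g^r(k)|\hat\nu^K(k)|^2 .
\]

A nonzero $k$ lies in $\frac{2\pi\ell}L\Z^d$ for at most $R_0|k|$ of the admissible values of $\ell$, and for none if $|k|<1/R_0$. Consequently,
\[
\sum_\ell\mathsf B_\ell\le R_0^2\,\|\rho_r*\nu^K\|_{L^2}^2\le C_{R_0,r,K}N.
\]
The last bound holds because a ball of radius $\frac12$ contains at most $2K$ points with $\zeta_i>0$. There are about $\sqrt L$ admissible values, so we can choose $\ell$ with $\E\mathsf B_\ell=o(N)$.

\smallskip
\noindent\textbf{Step 3: the limits.}
For the same reason, $\|\chi_{R_0}\nu^K\|_r^2$ is a bounded continuous local function of the configuration. As $\Lambda$ is uniformly translated,
\[
\frac1N\E\sum_a\|\chi^a\nu^K\|^2\longrightarrow R_0^{-d}\,\E_P\|\chi_{R_0}\nu^K\|_r^2 .
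\]
As $K\to\infty$, dominated convergence and \eqref{eq:bilinear} show that this tends to $R_0^{-d}\int\|\chi_{R_0}e_k\|_r^2\,dS(k)$. By Lemma \ref{lem:packet}, the latter tends to $2v_r(P)\int\chi^2\le2v_r(P)$ as $R_0\to\infty$.

After these limits, $\frac1N\E H(X')$ is therefore at most $v_r(P)-\frac12\g^r(0)(1-C\eta)$. By \eqref{eq:limits}, this tends to $e(P)$ as $\eta\to0$ and then $r\to0$. We conclude with \eqref{eq:compare} and \eqref{eq:entloss}.
\end{proof}

\section{Gibbs states carry no shear stress}\label{sec:shear}

Let $P$ be stationary with finite energy, and let $B\subset\R^d$ be bounded, open and connected. The potential of the exterior charges and the background is
\begin{equation}\label{eq:U}
U:=h^r+\sum_{x'\in X\setminus B}G^r(\cdot-x')-\sum_{x'\in X\cap B}\g^r(\cdot-x').
\end{equation}
Along a sequence $r'\to\infty$, its gradient in $B$ is the almost sure limit of $\sum_{x'\in X\setminus B}\nab G^{r'}(\cdot-x')$. Thus, up to an additive constant, $U$ is independent of $r$ and is a function of $X\setminus B$. It is smooth in $B$, where $\Delta U=1$. For $\bs\in\R^d$, set
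\[
H_B(x_1,\dots,x_n):=\sum_{i<j}\g(x_i-x_j)+\sum_i\big(U(x_i)+\bs\cdot x_i\big).
\]
If $X\cap B=\{x_1,\dots,x_n\}$, then \eqref{eq:force} gives $-\nab_{x_i}H_B=F(x_i)-\bs$.

\begin{defi}\label{def:gibbs}
The process $P$ is \emph{Gibbsian} if there are invariant random variables $\Theta\in(0,\infty)$ and $\bs\in\R^d$ with the following property. For every $B$ as above, given $X\setminus B$ and $n=X(B)$, the points in $B$ have a density proportional to $e^{-H_B/\Theta}$ on $B^n$.
\end{defi}

Theorem \ref{thm:pascal} follows by differentiation from the next statement. For a matrix $A$ of determinant one, $AP$ denotes the law of the image of $X$ under $A$. Its spectral measure is the image of $S$ under $A^{-T}$.

\begin{prop}\label{prop:shear}
Let $P$ be Gibbsian. If $\mathsf e,\mathsf e'$ are orthonormal vectors and $Ax=x+\theta(x\cdot\mathsf e')\mathsf e$ with $0<|\theta|\le1$, then $e(AP)\ge e(P)$.
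\end{prop}

\begin{proof}
Choose coordinates in which $Ax=x+\theta x^2\mathsf e$ and $\mathsf e$ is the first basis vector. Both sides of the inequality are additive over a countable decomposition of $P$ into invariant events. We may therefore assume that $\Theta$ and $\bs$ are bounded.

\smallskip
\noindent\textbf{Step 1: shear with slip.}
Let $r\le1$ and $R\ge2$. For $n\in\Z$, set $A_nx:=Ax+nR\mathsf e$, and define
\[
\mathsf T\delta_x:=(1-\chi_R(x))\,\delta_x+\chi_R(x)\sum_{n\in\Z}\chi_1\Big(\frac{(A_nx)^1}R\Big)\delta_{A_nx}.
\]
In words, a point of the box is sheared, and it is returned through the opposite face if it leaves. The identity $\sum_n\chi_1(\cdot+n)=1$ shows that $\mathsf T$ is a Markov kernel and that it preserves Lebesgue measure. It maps the cube $\Omega_1:=[-R,R]^d$ into itself and acts as the identity outside it. The set of $x$ for which $\mathsf T\delta_x$ is not a Dirac mass has volume at most $C\eta R^d$.

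Apply $\mathsf T$ independently to the points of $X$, obtaining points $\tilde x_i$. Then displace those lying in $\Omega_2:=[-2R,2R]^d$ by independent vectors of law $\rho_r$, obtaining points $x_i'$. The whole operation takes place in $B:=(-3R,3R)^d$.

The combined one-particle kernel sends Lebesgue measure to $\vartheta\,dx$, where $\vartheta=\rho_r*\indic_{\Omega_2}+\indic_{\Omega_2^c}$. We have $\vartheta\le2$, and $\vartheta=1$ at distances greater than one from $\partial\Omega_2$. Let $\delta H$ be the resulting change in $H_B$. The Gibbs property implies
\[
\E\Big[e^{-\delta H/\Theta}\prod_i\vartheta(x_i')^{-1}\ \Big|\ X\setminus B,\ X(B)\Big]\le1 .
\]
Using $z\ge1-e^{-z}$ with $z=\delta H/\Theta+\sum_i\log\vartheta(x_i')$, we deduce that
\begin{equation}\label{eq:lower}
\E\,\delta H\ge-CR^{d-1}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: the change in energy.}
Average first over the small displacements. Since $\Delta U=1$, each one raises the mean of $U$ by at most $Cr^2$.

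For a pair with both points outside $\Omega_1$, the mean interaction does not increase, because $\g$ is superharmonic. For a pair with a point in $\Omega_1$, the new mean interaction is $\g^r(\tilde x_i-\tilde x_j)$. Indeed, either both points are displaced, or they are at distance at least $R\ge2r$ and Newton's theorem applies. The old interaction is at least $\g^r(x_i-x_j)$.

Thus, up to an error $Cr^2X(\Omega_2)$, the mean of $\delta H$ is bounded above by the change produced by $\mathsf T$ alone when $\g$ is replaced by $\g^r$. Let $\mu:=\sum_i(\delta_{\tilde x_i}-\delta_{x_i})$, which has mass zero and is supported in $\Omega_1$. On $\Omega_1$, \eqref{eq:U} reads $U+\sum_{x'\in X\cap B}\g^r(\cdot-x')=h^r$. Hence
\[
\E\,\delta H\le\E\int(h^r+\bs\cdot x)\,d\mu+\frac12\E\|\mu\|_r^2+Cr^2R^d .
\]

Given $X$, the summands of $\mu$ are independent, and the mean of $\mu$ is $(\mathsf T-1)X=(\mathsf T-1)\nu$. The variance of a summand for $\|\cdot\|_r$ is at most $\g^r(0)$, and it vanishes when $\mathsf T\delta_{x_i}$ is a Dirac mass. The term containing $\bs$ has mean zero, because $\nu$ has mean zero conditionally on the invariant $\sigma$-algebra.

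We now apply \eqref{eq:bilinear}, approximating $h^r$ by $(G^{r'}-G^r)*\nu$. This gives
\begin{equation}\label{eq:upper}
\E\,\delta H\le\int\mathcal K_R(k)\,dS(k)+C\big(\eta\,\g^r(0)+r^2\big)R^d,
\end{equation}
where
\[
\mathcal K_R(k):=\hat\g^r(k)\,\mathrm{Re}\int e_{-k}\,(\mathsf T-1)e_k\,dx+\frac12\|(\mathsf T-1)e_k\|_r^2 .
\]

\smallskip
\noindent\textbf{Step 3: large boxes.}
Set $k':=A^{-T}k$. A change of variables yields
\[
(\mathsf T-1)e_k=\phi_R(\cdot/R)e_{k'}-\chi_Re_k,\qquad\phi_R(x):=\chi_1(x^1)\sum_{n}e^{-inRk^1}\chi(A^{-1}x-n\mathsf e).
\]
The functions $\phi_R$ are bounded in $C_c^\infty$, uniformly in $k$, and $|\phi_R|\le\chi$. By Lemma \ref{lem:packet}, $|\mathcal K_R(k)|\le C_{r,\eta}R^d\,\m(k)$.

If $k^1=0$, then $k'=k$ and $\mathcal K_R(k)=0$. Otherwise $k'\ne k$, the cross terms between the two frequencies are $o(R^d)$, and
\[
\limsup_{R\to\infty}R^{-d}\mathcal K_R(k)\le-\hat\g^r(k)\int\chi+\frac{\hat\g^r(k)+\hat\g^r(k')}2\int\chi^2\le\frac{\hat\g^r(k')-\hat\g^r(k)}2\int\chi^2 .
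\]
Combining \eqref{eq:lower} and \eqref{eq:upper} with Fatou's lemma, we find
\[
0\le\big(v_r(AP)-v_r(P)\big)\int\chi^2+C\big(\eta\,\g^r(0)+r^2\big).
\]
Let $\eta\to0$ and then $r\to0$, using \eqref{eq:limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pascal}]
The matrices $M=\mathsf e\otimes\mathsf e'$ with $\mathsf e,\mathsf e'$ orthonormal span the traceless matrices, so it suffices to treat those. With $A=I+\theta M$,
\[
e(AP)=\frac12\int G^r(Ax)\,d\Cs+\frac12\int\hat\g^r(A^{-T}k)\,dS-c_r .
\]
Since $P$ has finite energy, we may differentiate in $\theta$ under the integrals. By Proposition \ref{prop:shear}, the derivative vanishes at $\theta=0$. That is,
\[
\int(Mx)\cdot\nab G^r(x)\,d\Cs=\int(M^Tk)\cdot\nab\hat\g^r(k)\,dS.
\]
We have $|k||\nab\hat\g^r(k)|\le C|k|^{-2}\jp{rk}^{-d}$. So the right-hand side tends to zero as $r\to\infty$, by dominated convergence.
\end{proof}

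\section{Local limits of the dynamics}\label{sec:dyn}

Throughout this section, we assume that $\Ent(f_0|Q)\le CN$. The generator of the process is $L\Ac+\gamma_N\Sc$, where
\[
\Ac:=\sum_i\big(v_i\cdot\nab_{x_i}-\nab_{x_i}H\cdot\nab_{v_i}\big),\qquad\Sc:=\sum_{i<j}a_{ij}(\Pi_{ij}-1).
\]
Here $\Pi_{ij}$ averages over the direction of $v_i-v_j$. It is a conditional expectation under $Q$, and $\Pi_{ij}a_{ij}=a_{ij}$.

\subsection{Entropy dissipation}

\begin{lemma}\label{lem:dissip}
The function $t\mapsto\Ent(f_t|Q)$ is nonincreasing, and $\E[H+\sum_i|v_i|^2]\le CN$ at all times. If $\Psi_{ij}$ are functions of time and of the configuration with $|\Psi_{ij}|\le a_{ij}$, then for each $t$,
\begin{equation}\label{eq:dirichlet}
\Big|\int_0^t\E\sum_{i<j}(\Psi_{ij}-\Pi_{ij}\Psi_{ij})\,ds\Big|\le C_t\,N\gamma_N^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E=H+\frac12\sum_i|v_i|^2$. We have $H\ge-CN$. Also $L^{-dN}\int e^{-\beta H}dx\ge1$ by Jensen's inequality. These facts give $\E_Qe^{\beta\mathcal E/2}\le e^{CN}$. The entropy inequality then bounds $\E\,\mathcal E$ at time zero, and $\mathcal E$ is conserved.

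Let $\mathsf h_t=df_t/dQ$ and $\Is(\mathsf h):=\sum_{i<j}\E_Q\big[a_{ij}(\sqrt{\mathsf h}-\sqrt{\Pi_{ij}\mathsf h})^2\big]$. Suppose first that $\mathsf h_0$ is bounded above and away from zero. Composing with the Hamiltonian flow, which preserves $Q$, turns the forward equation into a linear differential equation in $L^2(Q)$ with bounded, strongly continuous coefficients. We may thus differentiate:
\[
\frac d{dt}\Ent(f_t|Q)=-\gamma_N\sum_{i<j}\E_Q\big[a_{ij}(\mathsf h_t-\Pi_{ij}\mathsf h_t)(\log\mathsf h_t-\log\Pi_{ij}\mathsf h_t)\big]\le-4\gamma_N\Is(\mathsf h_t).
\]
The integrated inequality extends to all data of finite entropy by approximation and lower semicontinuity. Hence $\int_0^t\Is(\mathsf h_s)\,ds\le CN/\gamma_N$.

Finally, $\E(\Psi_{ij}-\Pi_{ij}\Psi_{ij})=\E_Q[\Psi_{ij}(\mathsf h-\Pi_{ij}\mathsf h)]$. By Cauchy--Schwarz, the sum over $i<j$ is at most $2\Is(\mathsf h)^{1/2}(\E\sum_{i<j}a_{ij})^{1/2}$ in absolute value. Moreover $\E\sum_{i<j}a_{ij}\le CN$ by \eqref{eq:apriori}.
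\end{proof}

We can now form the local limit of Section \ref{ssec:local}. We keep the velocities as marks, which is possible along a further subsequence because of the bound on the kinetic energy. Fix a smooth positive weight $\omega$ of mean one. In the rest of this section, limiting expectations are weighted by $\omega$, so that the positions have law $P^\omega$. By Fatou's lemma, $\sum_{x_i\in B}|v_i|^2$ is integrable for bounded $B$.

\begin{prop}\label{prop:gibbs}
The process $P^\omega$ is Gibbsian.
\end{prop}

The proof occupies the next two subsections.

\subsection{The velocities}
Let $\Psi$ be a bounded continuous local function of a marked configuration with two distinguished points $i,j$. Suppose that it vanishes unless $|x_i|$, $|x_j|$, $|v_i-v_j|$ and the number of points in a ball containing $x_i,x_j$ are below a fixed bound. For finite $N$, its average over $y$ is at most $Ca_{ij}/N$, since $a$ is continuous and positive. So \eqref{eq:dirichlet} gives, in the limit,
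\[
\E\sum_{i\ne j}(\Psi-\Pi_{ij}\Psi)=0 .
\]
It follows that the conditional law of the velocities given $X$ is invariant under every $\Pi_{ij}$. In particular, it is invariant under the exchange of $v_i$ and $v_j$. Hence
\[
\Theta:=\frac1{2d}\E\big[|v_i-v_j|^2\,\big|\,X\big]
\]
does not depend on the pair $i\ne j$, and it is an invariant function of $X$. Since $\Theta\le\frac2d\E[|v_i|^2|X]$, the variable $\Theta X(B)$ is integrable for bounded $B$. Writing $v_i=\frac12(v_i+v_j)+\frac12(v_i-v_j)$, we also obtain
\begin{equation}\label{eq:cov}
\E\big[v_k\otimes(v_i-v_j)\,\big|\,X\big]=(\delta_{ki}-\delta_{kj})\,\Theta I .
\end{equation}

We claim that $\Theta>0$ almost surely. Place $\lfloor L/R\rfloor^d$ disjoint cubes of side $R$ in $\T_L$. Call a cube degenerate if it contains at most $K$ particles, two of which satisfy $|v_i-v_j|<\delta$. Under $Q$, given the positions, the cubes are degenerate independently, each with probability at most $CK^2\delta^d$.

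Apply the entropy inequality to $\log(1/\delta)$ times the number of degenerate cubes. For small $\delta$, their expected number under $f_s$ is at most $CN/\log(1/\delta)$. Now average over translations of the cubes, and let $N\to\infty$ and then $\delta\to0$. As $K$ and $R$ are arbitrary, the limiting velocities are almost surely distinct. This proves the claim.

\subsection{The positions}
For $x\in X$, let $\zeta_\delta(x):=\zeta\big(2\sum_{x'\in X\setminus\{x\}}\zeta(|x-x'|/\delta)\big)$. This cutoff vanishes if another point lies within distance $\delta$ of $x$, and it equals one if none lies within $2\delta$.

\smallskip
\noindent\textbf{Step 1: an identity for pairs.}
Consider vector-valued test functions
\begin{equation}\label{eq:test}
\psi_{ij}=\psi_0(x_i,x_j)\,\zeta_\delta(x_i)\,\zeta_{\delta'}(x_j)\,\Xi(X\setminus\{x_i,x_j\}),\qquad\psi_0\in C_c^\infty.
\end{equation}
Only boundedly many $\psi_{ij}$ are nonzero. To begin with, let $\Xi(X')=\Xi_0(X'(\varphi_1),\dots,X'(\varphi_l))$, where $\Xi_0$ and the $\varphi_a$ are smooth and compactly supported. We take $\varphi_1\ge0$ equal to one on a ball so large that the other factors in \eqref{eq:test}, and the $X'(\varphi_a)$ with $a\ge2$, depend only on the points inside it. Since $|\nab\varphi_1|^2\le C\varphi_1$, we then have $\sum_k|\nab_{x_k}\psi_{ij}|^2\le C$.

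Let $b(w)=\zeta(|w|/\lambda)w$ and $\Phi:=\sum_{i\ne j}\psi_{ij}\cdot b(v_i-v_j)$. This function is bounded. Apply Dynkin's formula to the integral over $y$ of $\omega(s,y)$ times $\Phi$ of the translated configuration. The collisions contribute $O(\gamma_N)$, since $\E\sum_{i<j}a_{ij}\le CN$. After division by $L$, we get
\[
\bar\E[\omega\,\Ac\Phi]=O\big((1+\gamma_N)/L\big)\to0.
\]

The forces enter $\Ac\Phi$ only through differences between two points of a bounded set $B$. For finite $N$, the force on $x_i$ is $F^r(x_i)-\nab\g_L^r*\nu(x_i)$. For $r\ge1$, Sobolev embedding and \eqref{eq:apriori} give
\[
\bar\E\sup_B|\nab^2\g_L^r*\nu|^2\le C\int\jp k^{2d}\hat\rho(rk)^4\,dS_N\le Cr^{-2}.
\]
So we may replace the force by $F^r$ at the cost of an error $O(1/r)$, uniformly in $N$.

After this replacement, $\Ac\Phi$ is a continuous local function which is bounded in $L^2$, so we can let $N\to\infty$. We then let $r\to\infty$ and $\lambda\to\infty$, and find
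\[
\E\sum_{i\ne j}\Big[\Big(\sum_kv_k\cdot\nab_{x_k}\Big)\psi_{ij}\cdot(v_i-v_j)+\psi_{ij}\cdot\big(F(x_i)-F(x_j)\big)\Big]=0 .
\]
Conditioning on $X$ and using \eqref{eq:cov}, we arrive at
\begin{equation}\label{eq:pair}
\E\sum_{i\ne j}\Big[\Theta\,(\nab_{x_i}-\nab_{x_j})\cdot\psi_{ij}+\psi_{ij}\cdot\big(F(x_i)-F(x_j)\big)\Big]=0 .
\end{equation}
The factor $\Xi$ is no longer differentiated, and the terms multiplying it are integrable. By the monotone class theorem, \eqref{eq:pair} holds for every bounded measurable $\Xi$.

\smallskip
\noindent\textbf{Step 2: averaging out the second point.}
Let $\psi_i=\psi_0(x_i)\zeta_\delta(x_i)\Xi(X\setminus\{x_i\})$, where $\psi_0\in C_c^\infty(\R^d;\R^d)$ and $\Xi$ is bounded and local. Let $\varphi\in C_c^\infty(\R^d\setminus\{0\})$ have integral one. For large $R$, we may use \eqref{eq:pair} with $\psi_{ij}=\psi_i\,R^{-d}\varphi(x_j/R)\zeta_{\delta'}(x_j)$.

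By the ergodic theorem, as $R\to\infty$, the averages
\[
R^{-d}\sum_j\varphi(x_j/R)\zeta_{\delta'}(x_j),\qquad R^{-d}\sum_j\big(\Theta\nab_{x_j}+F(x_j)\big)\big[\varphi(x_j/R)\zeta_{\delta'}(x_j)\big]
\]
converge in $L^1$ to invariant variables $\alpha$ and $\bs'$. The first average is bounded, and so is $\sum_i\psi_i$. We obtain
\[
\E\sum_i\Big[\alpha\big(\Theta\,\nab_{x_i}\cdot\psi_i+\psi_i\cdot F(x_i)\big)-\bs'\cdot\psi_i\Big]=0 .
\]
Again this extends to every bounded measurable $\Xi$, which may now include invariant factors.

Almost surely, $\alpha>0$ for all small $\delta'$, since $X$ is simple and its conditional intensity is one. Use the first $\delta'\in\{1,\frac12,\frac13,\dots\}$ for which this happens, and set $\bs:=\bs'/\alpha$.

\smallskip
\noindent\textbf{Step 3: conclusion.}
Fix $B$ as in Definition \ref{def:gibbs}. Let $\varpi$ be the conditional law of the randomly labeled points in $B$, given $X\setminus B$ and their number $n$. The variables $\Theta$, $\bs$ and $\nab U$ are functions of $X\setminus B$. The identity of Step 2, applied to a countable dense family of product test functions, shows that almost surely
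\[
\Theta\,\nab\varpi+\varpi\,\nab H_B=0
\]
in the sense of distributions on the set of $n$-tuples of distinct points of $B$. This set is open and connected, and it carries $\varpi$. Therefore $\varpi$ is proportional to $e^{-H_B/\Theta}$. This proves Proposition \ref{prop:gibbs}.\qed

\section{The Euler limit}\label{sec:euler}

\subsection{The commutator}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
It suffices to argue along a subsequence for which the local limit exists. Write $\xi$ also for $\xi(s,\cdot/L)$, and let $D\xi$ denote the derivative in the macroscopic variable. In microscopic variables, $\As[\xi]=L\sum_{i<j}(\xi(x_i)-\xi(x_j))\cdot\nab\g_L(x_{ij})$. We split it as $\As_r^<+\As_r^>$, according to $\nab\g_L=\nab G^r+\nab\g_L^r$.

\smallskip
\noindent\textbf{Step 1: short range.}
By Taylor's formula, \eqref{eq:G} and \eqref{eq:apriori},
\begin{equation}\label{eq:short}
\As_r^<=\frac12\sum_{i\ne j}\big(D\xi(x_i)\,x_{ij}\big)\cdot\nab G^r(x_{ij})+\text{error},\qquad\E|\text{error}|\le C_{r,\xi}\,N/L.
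\end{equation}
Since $\dive\xi=0$, we can write $D\xi=\sum_l\omega_l(s,y)M_l$ in a fixed basis of traceless matrices. The kernels $\kappa_{l,r}(x):=(M_lx)\cdot\nab G^r(x)$ are bounded by $C\g$, uniformly in $r$. By \eqref{eq:defK},
\[
\limsup_{N\to\infty}\frac1N|\bar\E\As_r^<|\le C\|\nab\xi\|_{L^\infty}\Ds+\sum_l\Big|\int\kappa_{l,r}\,d\Cs^{\omega_l}\Big| .
\]
Each $\omega_l$ is a linear combination of two smooth positive weights of mean one. By Proposition \ref{prop:gibbs} and Theorem \ref{thm:pascal}, the last sum tends to zero as $r\to\infty$.

\smallskip
\noindent\textbf{Step 2: long range.}
Let $h:=\g_L*\rho_r*\nu$. Since $\nab\g_L^r(0)=0$ and $\dive\xi=0$,
\[
\As_r^>=L\int\xi\cdot\nab(\g_L^r*\nu)\,d\nu=L\int\nab h\cdot\rho_r*(\xi\nu).
\]
Let $\tilde\rho_r(z):=z\rho_r(z)$. Taylor's formula gives
\[
\rho_r*(\xi\nu)=-\xi\,\Delta h-L^{-1}D\xi\,(\tilde\rho_r*\nu)+O(r^2L^{-2})\,\rho_r*|\nu| .
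\]
The first term is handled by the stress-tensor identity used in \cite{Se,RS}, which here reads
\[
-L\int(\xi\cdot\nab h)\Delta h=\int D\xi:\nab h\otimes\nab h.
\]
By Cauchy--Schwarz and \eqref{eq:apriori},
\begin{equation}\label{eq:long}
\E|\As_r^>|\le C\|\nab\xi\|_{L^\infty}\,\E\big[V_r+\|\tilde\rho_r*\nu\|_{L^2}^2\big]+C_{r,\xi}\,N/L .
\end{equation}

As $\tilde\rho_r$ has integral zero, $\|\tilde\rho_r*\nu\|_{L^2}^2=\sum_{i,j}\kappa_r(x_{ij})$, where $\kappa_r$ is the autocorrelation of $\tilde\rho_r$. This kernel is supported in $B_{2r}$ and bounded by $Cr^{2-d}$, hence by $C\g$. It has integral zero, and
\[
\hat\kappa_r(k)=r^2|\nab\hat\rho(rk)|^2\le C|k|^{-2}\jp{rk}^{-d}.
\]
By Lemma \ref{lem:defect},
\[
\limsup_{N\to\infty}\frac1N\bar\E\big[V_r+\|\tilde\rho_r*\nu\|_{L^2}^2\big]\le C\Ds+v_r(P)+\int\hat\kappa_r\,dS .
\]
The last two terms tend to zero as $r\to\infty$.

\smallskip
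Together, the two steps give $\limsup\frac1N|\bar\E\As[\xi]|\le C\|\nab\xi\|_{L^\infty}\Ds$. Proposition \ref{prop:defect} completes the proof.
\end{proof}

Taking $r=1$ in \eqref{eq:short} and \eqref{eq:long}, we also see that $\E|\As[\xi]|\le C_\xi N$ at every time.

\subsection{The kinetic stress}
Let $u$ and $\Hc$ be as in Theorem \ref{thm:main}. Write $u_i:=u(s,y_i)$ and $w_i:=v_i-u_i$. Under $Q_{u(s)}$, given the positions, the $w_i$ are independent centered Gaussian vectors with covariance $\beta^{-1}I$.

\begin{lemma}\label{lem:kinetic}
If $\Ent(f_0|Q)\le CN$, then
\[
\beta\,\Big|\int_0^t\E\sum_iDu(y_i):w_i\otimes w_i\,ds\Big|\le C\|\nab u\|_{L^\infty}\int_0^t\Hc(s)\,ds+o(N),
\]
with $C$ depending only on $d$.
\end{lemma}

\begin{proof}
Divide $\T_L$ into equal cubes $c$ of side between $R$ and $2R$. Let $n_c$ be the number of particles in $c$, and $\bar w_c$ the mean of their $w_i$. Let $M_c$ be the value of $Du$ at the center of $c$. We have
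\[
\sum_{i\in c}w_i\otimes w_i=n_c\,\bar w_c\otimes\bar w_c+\frac1{n_c}\sum_{i<j\in c}(w_i-w_j)^{\otimes2}.
\]
Replacing $Du(y_i)$ by $M_c$ and $w_i-w_j$ by $v_i-v_j$ costs $O(NR/L)$ in expectation.

Consider first the pairs with $|v_i-v_j|\le\lambda$. For $i,j$ in the same cube $c$, let
\[
\Psi_{ij}:=n_c^{-1}M_c:(v_i-v_j)^{\otimes2}\,\indic_{|v_i-v_j|\le\lambda},
\]
and let $\Psi_{ij}:=0$ otherwise. Then $|\Psi_{ij}|\le C_{R,\lambda,u}\,a_{ij}$. Also $\Pi_{ij}\Psi_{ij}=0$, because $M_c$ is traceless. By \eqref{eq:dirichlet}, these pairs contribute $o(N)$.

For large $N$, the remaining terms are bounded by $C\|\nab u\|_{L^\infty}$ times
\[
\sum_cn_c|\bar w_c|^2+\sum_i|w_i|^2\indic_{|w_i|\ge\lambda/4}.
\]
Apply the entropy inequality relative to $Q_{u(s)}$ to $\beta/4$ times each of these two sums. The results are at most $\Hc(s)+CNR^{-d}$ and $\Hc(s)+No_\lambda(1)$, where $o_\lambda(1)\to0$ as $\lambda\to\infty$. Let $N\to\infty$, and then $R,\lambda\to\infty$.
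\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $W:=\sum_i(\frac12|u_i|^2-u_i\cdot v_i)$. Then $dQ_u/dQ=e^{-\beta W}$, so
\[
\Hc(t)=\Ent(f_t|Q)+\beta\,\E W(t).
\]
The entropy inequality gives $\frac\beta4\E\sum_i|w_i|^2\le\Hc(0)+CN$ at time zero. Hence $\Ent(f_0|Q)=O(N)$, and the results of Section \ref{sec:dyn} apply. In particular, $\Hc(t)=O(N)$ uniformly on $[0,T]$, and
\begin{equation}\label{eq:HW}
\Hc(t)-\Hc(s)\le\beta\big(\E W(t)-\E W(s)\big)\qquad\text{for }s\le t.
\end{equation}

Along a trajectory, \eqref{eq:euler} gives $\frac d{dt}u_i=-\nab p(y_i)+Du(y_i)w_i$. Dynkin's formula yields
\begin{equation}\label{eq:dW}
\frac d{dt}\E W=\E\Big[\sum_iw_i\cdot\nab p(y_i)-\sum_iDu(y_i):w_i\otimes w_i+\As[u]+\frac{\gamma_N}2\sum_{i<j}a_{ij}(u_i-u_j)\cdot(v_i-v_j)\Big].
\end{equation}
By \eqref{eq:rate} and \eqref{eq:apriori}, the last term is $O(N\gamma_N/L)=o(N)$.

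For the first term, normalize $p$ to have mean zero and write
\[
\sum_iw_i\cdot\nab p(y_i)=\frac d{dt}\sum_ip(t,y_i)-\sum_i(\partial_tp+u\cdot\nab p)(t,y_i).
\]
Both $p$ and $\partial_tp+u\cdot\nab p$ have mean zero. By Lemma \ref{lem:apriori}, the time integral of this term has expectation $O(N/L)$.

The two middle terms are estimated by Lemma \ref{lem:kinetic} and Theorem \ref{thm:comm}, noting that $\Ent(f_s^X|\mathbb Q)\le\Hc(s)$. We obtain
\[
\Hc(t)\le\Hc(0)+C\|\nab u\|_{L^\infty}\int_0^t\Hc(s)\,ds+o(N).
\]
Divide by $N$ and take the upper limit, using Fatou's lemma for the bounded functions $\Hc/N$. Gr\"onwall's lemma then gives \eqref{eq:main}.

Suppose now that $\Hc(0)=o(N)$. The right-hand side of \eqref{eq:dW} is $O(N)$. So \eqref{eq:HW} implies $\Hc(t)\le\Hc(s)+CN(t-s)$ for $s\le t$, and the convergence $\Hc(t)/N\to0$ is uniform on $[0,T]$.

Finally, let $\bar\varphi(y)$ be the average of $\varphi(y,\cdot)$ against the Maxwellian centered at $u(t,y)$. Under $Q_{u(t)}$, given the positions, the variables $\varphi(y_i,v_i)-\bar\varphi(y_i)$ are independent and centered, with uniformly bounded exponential moments near zero. For small $\lambda>0$, the entropy inequality gives
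\[
\frac1N\E\Big|\sum_i\big(\varphi(y_i,v_i)-\bar\varphi(y_i)\big)\Big|\le\frac{\Hc(t)+\log2}{\lambda N}+C\lambda .
\]
The left-hand side therefore tends to zero. Moreover $\frac1N\sum_i\bar\varphi(y_i)\to\int\bar\varphi$ in $L^1$, by Lemma \ref{lem:apriori} and uniform approximation. This proves \eqref{eq:emp}.
\end{proof}

\end{document}
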